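\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Global unique continuation from two times]
{Global unique continuation from two times for the Schr\"odinger equation with bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification.} Primary: 35B60, 35Q41; Secondary: 42A38, 35J96.}
\thanks{\textit{Key words and phrases.} Unique continuation, Schr\"odinger equation,
Hardy uncertainty principle, Morgan uncertainty principle.}

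\begin{abstract}
We construct, in every dimension, a real, smooth and bounded potential $V(x,t)$
and a nonzero solution of $i\partial_tu+\Delta u=Vu$ which has compact support at both $t=0$ and $t=T$.
Hence neither unique continuation from a half space at two times nor the dynamical Hardy uncertainty principle
extends to all bounded potentials.
We also show that the only obstruction is a polynomial tail at intermediate times.
Uniqueness holds if the solution has a bounded moment of order
$N>\frac12+T^2\|V\|_\infty^2/(2\pi^2)$, and the quadratic dependence on $V$ is optimal.
It holds with no moment condition if $V$ is uniformly continuous in $x$.
In both cases we obtain the one-sided Hardy and Morgan principles with their optimal constants.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper asks how small a nonzero solution of the Schr\"odinger equation
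\begin{equation}\label{eq}
i\partial_tu+\Delta u=V(x,t)u\quad\text{in }\R^n\times[0,T]
\end{equation}
can be at two different times.
Solutions are taken in $C([0,T];L^2(\R^n))$.
Potentials are bounded, and complex-valued unless we say otherwise,
so that \eqref{eq} amounts to the inequality $|(i\partial_t+\Delta)u|\leq C|u|$.

Kenig and Sogge~\cite{KS} proved that a solution which vanishes in a half space of $\R^{n+1}$
is zero if $V\in L^{(n+2)/2}(\R^{n+1})$.
Seo~\cite{S} proved the same when $|V|$ is dominated by a small time-independent potential
in a range of Fefferman--Phong classes.
For many potentials it is enough that the solution vanish in a half space of $\R^n$ at just two times.
This was found by Zhang~\cite{Z} for the cubic equation on the line,
and developed by Kenig, Ponce and Vega~\cite{KPV} and by Ionescu and Kenig~\cite{IK}.

Escauriaza, Kenig, Ponce and Vega~\cite{EKPV1,EKPV2} then replaced vanishing by decay.
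Their dynamical form of Hardy's uncertainty principle says that $u\equiv0$ if
\begin{equation}\label{hardy}
\big\|e^{|x|^2/\beta^2}u(0)\big\|+\big\|e^{|x|^2/\alpha^2}u(T)\big\|<\infty,\qquad\alpha\beta<4T,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R^n)$.
The bounded potential is required either to satisfy
\begin{equation}\label{decay}
\lim_{R\rightarrow\infty}\|V\|_{L^1([0,T];L^\infty(|x|>R))}=0,
\end{equation}
or to be a real time-independent function plus a term with Gaussian decay.
Under \eqref{decay} there are also a principle of Morgan type, with a non-optimal constant~\cite{EKPV3},
and one of Paley--Wiener type~\cite{KPV2}.
We refer to the surveys~\cite{EKPV4,FM}, and to~\cite{JPR} for a recent use of Morgan's principle.

As far as we know, it has remained open whether boundedness of $V$ alone is enough in these two-time theorems.
It is enough for the corresponding equation on a lattice~\cite{JLMP,FV}.
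Moreover, the basic convexity estimate
\begin{equation}\label{formal}
\big\|e^{\lambda x_1}u(t)\big\|\leq
C\big\|e^{\lambda x_1}u(0)\big\|^{1-t/T}\big\|e^{\lambda x_1}u(T)\big\|^{t/T}
\end{equation}
holds formally with $C$ depending only on $T\|V\|_\infty$.
The difficulty is that the computation behind \eqref{formal} presupposes that the left-hand side is finite,
and the additional hypotheses on $V$ serve to guarantee this.

Our main result is that this difficulty is real, and that the answer is negative in a strong form.
Let $\Sigma^N$ be the space of functions with $x^\mu\partial^\nu f\in L^2$ for $|\mu|+|\nu|\leq N$.

\begin{thm}\label{thm1}
Let $n\geq1$, $T>0$, and let $N$ be a positive odd integer.
There are a real-valued potential $V\in C^\infty\cap L^\infty(\R^n\times[0,T])$
and a nonzero solution $u\in C([0,T];\Sigma^N)$ of \eqref{eq}
such that $u(0)$ and $u(T)$ both have compact support.
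If $n=1$, one can also arrange that
\begin{equation}\label{size}
\limsup_{|x|\rightarrow\infty}\ \sup_t|V(x,t)|\leq64\sqrt N/T.
\end{equation}
\end{thm}

This is a global phenomenon. It occurs already for $n=1$, where local unique continuation holds for all bounded potentials,
and so it differs from the local counterexamples of Lascar and Zuily in dimensions $n\geq2$ (see~\cite{FLL} for both facts).

The second theorem describes what remains true. We write $x_+=\max(x_1,0)$ and
$$M=\lim_{R\rightarrow\infty}\|V\|_{L^\infty(\{x_1>R\}\times[0,T])}\leq\|V\|_\infty.$$

\begin{thm}\label{thm2}
Let $u$ solve \eqref{eq} with $V$ bounded. Let $1<p<\infty$, $1/p+1/q=1$, $a,b>0$, and suppose that
\begin{equation}\label{morgan}
\big\|e^{(ax_+)^p/p}u(0)\big\|+\big\|e^{(bx_+)^q/q}u(T)\big\|<\infty,\qquad 2Tab>\sin\frac\pi p.
\end{equation}
Then $u\equiv0$ under either of the following conditions.
\begin{enumerate}
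\item[(i)] $\sup_t\|x_+^Nu(t)\|<\infty$ for some $N>\dfrac12+\dfrac{M^2T^2}{2\pi^2}$.
\item[(ii)] $V=V_1+V_2$, where $V_1$ is bounded and uniformly continuous in $x_1$, uniformly in the other variables,
and $\|V_2\|_{L^1([0,T];L^\infty(x_1>R))}\rightarrow0$ as $R\rightarrow\infty$.
\end{enumerate}
\end{thm}

By \eqref{size}, the threshold in (i) has the right order as $MT\rightarrow\infty$.
(For $n\geq2$, multiply the one-dimensional example by a free Schwartz solution in the other variables.)
We do not determine the best coefficient of $M^2T^2$.
For $V=0$, Theorem~\ref{thm2} corresponds to Nazarov's one-sided form~\cite{N} of Morgan's theorem~\cite{Mo},
in which the constant $\sin(\pi/p)$ is optimal.
For $p\neq2$ the theorem appears to be new even under \eqref{decay}.
Two special cases deserve a separate statement.

\begin{cor}\label{cor}
Let $u$ solve \eqref{eq} with $V$ bounded, and assume {\rm(i)} or {\rm(ii)}.
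If $u(0)$ and $u(T)$ vanish in the half space $\{x_1>0\}$, or if \eqref{hardy} holds, then $u\equiv0$.
\end{cor}

The idea behind Theorem~\ref{thm1} is as follows.
A compactly supported function with a weak singularity at the origin emits a tail $|x|^{-N-1}e^{ix^2/4t}$.
An incoming tail $|x|^{-N-1}e^{-ix^2/4(T-t)}$ collapses to the origin at time $T$.
A bounded potential which oscillates with the difference of the two phases turns the first tail into the second.
This is the resonance of von Neumann and Wigner~\cite{NW},
and trading one mode for another is also the principle of Meshkov's example~\cite{Me}.
What is left over decays rapidly, and can be removed exactly because it is dominated by the tail.

For Theorem~\ref{thm2} we first show that the left-hand side of \eqref{formal} is finite.
We then observe that $\log\|e^{\lambda x_1}u(t)\|$, as a function of $(\lambda,\lambda t)$,
satisfies a Monge--Amp\`ere inequality at large scales, as a consequence of Heisenberg's inequality.
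This takes the place of the iteration in~\cite{EKPV2} and treats all $p$ at once.

Section~\ref{sec2} collects two standard tools.
Theorem~\ref{thm1} is proved in Section~\ref{sec3}.
Section~\ref{sec4} shows that exponential decay persists under (i) or (ii),
and Section~\ref{sec5} contains the proofs of Theorem~\ref{thm2} and Corollary~\ref{cor}.
We write $D=-i\partial_{x_1}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\Sch$ is the Schwartz space.
Constants $C$ may change from line to line.

\section{Preliminaries}\label{sec2}

Since $V$ is bounded, the Cauchy problem for \eqref{eq} is well posed in $L^2$ in both time directions.
In particular, a nonzero solution has $u(t)\neq0$ for every $t$.

\subsection{The spaces $\Sigma^k$}

\begin{lem}\label{lem:schwartz}
Let $J$ be a compact interval and let $V\in C^\infty(\R\times J)$ satisfy
\begin{equation}\label{symb}
|\partial_x^kV(x,t)|\leq C_k\langle x\rangle^k,\qquad k\geq0.
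\end{equation}
If $g\in C(J;\Sigma^k)$, then a solution of $i\partial_tu+\partial_x^2u=Vu+g$ which belongs to $\Sigma^k$
at one time belongs to $C(J;\Sigma^k)$.
The propagators of the homogeneous equation are topological isomorphisms of $\Sch(\R)$.
\end{lem}

\begin{proof}
Multiplication by $V$ is bounded on $\Sigma^k$ by Leibniz' rule.
So is $e^{it\partial_x^2}$, because $xe^{it\partial_x^2}=e^{it\partial_x^2}(x+2tD)$.
Now iterate Duhamel's formula in $\Sigma^k$, and recall that $\Sch=\bigcap_k\Sigma^k$.
\end{proof}

\subsection{Logarithmic convexity}
The next computation goes back to Agmon and Nirenberg~\cite{AN},
and is used in a similar form in~\cite{EKPV1}.

\begin{lem}\label{lem:freq}
Let $S(\sigma)$ be symmetric and $A(\sigma)$ skew-symmetric differential operators.
Let $v(\sigma)\neq0$ be a sufficiently regular solution of $v'=Sv+Av+f$, with $\|f\|\leq m(\sigma)\|v\|$. Put
$$\Lambda=\frac{\langle Sv,v\rangle}{\|v\|^2},\qquad\Theta=\frac{\|(S-\Lambda)v\|}{\|v\|}.$$
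Then $|(\log\|v\|)'-\Lambda|\leq m$ and
$$\Lambda'\geq\frac{\langle(S'+[S,A])v,v\rangle}{\|v\|^2}+2\Theta^2-2m\Theta.$$
\end{lem}

\begin{proof}
We have $(\|v\|^2)'=2\langle Sv,v\rangle+2\re\langle v,f\rangle$ and
$$\langle Sv,v\rangle'=\langle(S'+[S,A])v,v\rangle+2\|Sv\|^2+2\re\langle Sv,f\rangle.$$
Differentiate the quotient and use $\|Sv\|^2/\|v\|^2=\Lambda^2+\Theta^2$.
The terms containing $f$ combine to $2\re\langle(S-\Lambda)v,f\rangle/\|v\|^2$.
\end{proof}

If $u$ solves \eqref{eq} and $\phi=\phi(x_1)$ is real, then $v=e^\phi u$ solves
\begin{equation}\label{conj}
\partial_tv=S_\phi v+A_\phi v-iVv,\qquad S_\phi=2\phi'D-i\phi'',\quad A_\phi=i(\Delta+\phi'^2).
\end{equation}
We only use weights for which $\phi'$ and its derivatives are bounded,
and for which we already know that $e^\phi u\in C([0,T];L^2)$.
The regularity required in Lemma~\ref{lem:freq} is then obtained by mollification.
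Let $\psi_\eps\geq0$ be a standard mollifier in $x$ and put $v_\eps=e^\phi(\psi_\eps\ast u)$.
This function is Lipschitz in $t$ with values in every $H^k$,
and it solves \eqref{conj} with $-iVv$ replaced by $f_\eps=-ie^\phi(\psi_\eps\ast Vu)$.
We have $v_\eps\rightarrow v$ in $C([0,T];L^2)$, $f_\eps\rightarrow-iVv$ in $L^1([0,T];L^2)$, and
$\|f_\eps(t)\|\leq e^{C\eps}\|Vv(t)\|$.
Thus, if $v\neq0$ and $\|Vv\|\leq m_0\|v\|$ on a compact time interval,
then $\|f_\eps\|\leq m\|v_\eps\|$ there for any $m>m_0$ and all small $\eps$.
The differential inequalities below are to be applied to $v_\eps$;
we let $\eps\rightarrow0$ after integrating them.

\section{Solutions with compact support at two times}\label{sec3}

In this section $n=1$ until the last paragraph.
We put $\gamma=N+1$, which is an even integer.
For $\kappa\in\R$, let $\W(\kappa)$ be the set of even functions $f\in C^\infty(\R)$ such that
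\begin{equation}\label{tail}
e^{-i\kappa x^2/4}f(x)\sim\sum_{l\geq0}c_l\,x^{-\gamma-2l}\quad\text{as }|x|\rightarrow\infty,\qquad c_0\neq0,
\end{equation}
where the expansion may be differentiated any number of times.
Adding an even Schwartz function preserves $\W(\kappa)$ and the coefficients $c_l$.
Two elements with the same coefficients differ by a Schwartz function.

The first lemma exchanges one tail for another.

\begin{lem}\label{lem:swap}
Let $J=[t_1,t_2]$, and let $\kappa_0>\kappa_1$ be two solutions of $\kappa'=-\kappa^2$ on $J$.
For each $f\in\W(\kappa_0(t_1))$ there is a real potential $V\in C^\infty(\R\times J)$,
even in $x$ and zero for $t$ near $t_1$ and $t_2$, which satisfies \eqref{symb} and
\begin{equation}\label{swapsize}
\limsup_{|x|\rightarrow\infty}\ \sup_t|V(x,t)|\leq\frac8{|J|}+\gamma\max_J(\kappa_0-\kappa_1),
\end{equation}
such that the solution with $u(t_1)=f$ has $u(t_2)\in\W(\kappa_1(t_2))$.
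\end{lem}

\begin{proof}
Put $d=\kappa_0-\kappa_1$ and $\kappa_m=\kappa_0-md$ for $m\in\mathbb Z$.
We first solve the equation with formal series
$$U=\sum_{l\geq0}\sum_{m}c_{m,l}(t)\,x^{-\gamma-2l}e^{i\kappa_mx^2/4},\qquad
V=2\re\Big(e^{-idx^2/4}\sum_{l\geq0}w_l(t)\,x^{-2l}\Big).$$
One has $\kappa_m'+\kappa_m^2=m(m-1)d^2$. Comparing coefficients, we see that
$i\partial_tU+\partial_x^2U=VU$ holds when $c_{m,0}=0$ for $m\neq0,1$ and, for all $m$ and $l\geq0$,
\begin{equation}\label{rec}
\begin{aligned}
&-\tfrac14m(m-1)d^2c_{m,l+1}+ic_{m,l}'-i(\gamma+2l-\tfrac12)\kappa_mc_{m,l}\\
&\qquad+(\gamma+2l-2)(\gamma+2l-1)c_{m,l-1}
=\sum_{j=0}^l\big(w_jc_{m-1,l-j}+\overline{w_j}\,c_{m+1,l-j}\big).
\end{aligned}
\end{equation}
Here $c_{m,-1}=0$.
For $m\neq0,1$, this defines $c_{m,l+1}$ in terms of quantities of order at most $l$,
and only finitely many coefficients of each order are nonzero.
For $m=0,1$ the first term is absent, and \eqref{rec} is a linear system of ordinary differential equations
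for $(c_{0,l},c_{1,l})$. We solve it with the value $(c_l,0)$ at $t_1$, where $c_l$ are the coefficients of $f$.
It remains to choose the $w_l$.

For $l=0$ take $w_0=i\mu$ with $\mu$ real. The system is
$$c_{0,0}'=(\gamma-\tfrac12)\kappa_0c_{0,0}-\mu c_{1,0},\qquad
c_{1,0}'=(\gamma-\tfrac12)\kappa_1c_{1,0}+\mu c_{0,0}.$$
Choose a smooth function $\vartheta(t)$ which is $0$ near $t_1$, is $\pi/2$ on the second half of $J$,
and satisfies $|\vartheta'|\leq4/|J|$. Set
$$\mu=\vartheta'+(\gamma-\tfrac12)\,d\sin\vartheta\cos\vartheta.$$
Then the solution is $r(t)(\cos\vartheta,\sin\vartheta)$, where $r(t_1)=c_0$ and
$$r'=(\gamma-\tfrac12)(\kappa_0\cos^2\vartheta+\kappa_1\sin^2\vartheta)\,r.$$
So on the second half of $J$ we have $w_0=0$, $c_{0,0}=0$ and $c_{1,0}\neq0$.

Fix a compact interval $J'$ in the interior of this second half. For $l\geq1$ we take $w_l\in C_0^\infty(J')$.
On $J'$, the equation \eqref{rec} with $m=0$ is a scalar linear equation for $c_{0,l}$.
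Its source is $\overline{w_l}\,c_{1,0}$ plus terms which have already been determined.
Since $c_{1,0}\neq0$, we can choose $w_l$ so that $c_{0,l}$ vanishes at the right endpoint of $J'$.
To the right of $J'$ all the $w_j$ vanish, and induction on $l$ in \eqref{rec} shows that $c_{m,l}=0$ there for $m\neq1$.
In the same way, $c_{m,l}=0$ near $t_1$ for $m\neq0$.

Now sum the two series by Borel's method. That is, multiply the terms of order $l$ by $\chi(x/R_l)$,
where $\chi$ is real, smooth, even, zero near the origin and $1$ near infinity, and $R_l$ increases fast enough.
The resulting $V$ is real and satisfies \eqref{symb}.
It satisfies \eqref{swapsize} because $|V|\leq2|\mu|+O(x^{-2})$.
Each derivative of a term costs at most a factor $\langle x\rangle^2$,
and the equation holds to every order. Therefore
$$i\partial_tU+\partial_x^2U-VU\in C^\infty(J;\Sch),\qquad U(t_1)-f\in\Sch,\qquad U(t_2)\in\W(\kappa_1(t_2)).$$
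By Lemma~\ref{lem:schwartz}, $u-U\in C(J;\Sch)$. As $u$ is even, the lemma follows.
\end{proof}

The same argument with all $w_l=0$ applies to the free solution with data in $\W(\kappa_0(t_1))$.
It shows that this solution lies in $\W(\kappa_0(t))$ for each $t\in J$.
The expansion \eqref{tail} is uniform in $t$, and all derivatives of the solution are polynomially bounded.

The second lemma removes a rapidly decaying error by a real potential.
We prescribe the density and recover the phase from the continuity equation,
as in Madelung's formulation~\cite{Ma}.

\begin{lem}\label{lem:glue}
Let $u_1,u_2$ be smooth even solutions of the free equation on $\R\times[t_1,t_2]$,
with equal $L^2$ norms and polynomially bounded derivatives. Suppose that
$$|u_1|,|u_2|\geq c\langle x\rangle^{-\gamma}>0,\qquad u_1-u_2\in C^\infty([t_1,t_2];\Sch).$$
Then there are a real potential $V\in C_0^\infty((t_1,t_2);\Sch)$ and a solution $u$
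which equals $u_1$ for $t$ near $t_1$ and $u_2$ for $t$ near $t_2$.
\end{lem}

\begin{proof}
In this proof, Schwartz means belonging to $C^\infty([t_1,t_2];\Sch)$.
The densities $\rho_k=|u_k|^2$ and currents $j_k=2\im(\overline{u_k}\partial_xu_k)$
satisfy $\partial_t\rho_k+\partial_xj_k=0$.
Take a smooth $\chi(t)\in[0,1]$ which is $0$ near $t_1$ and $1$ near $t_2$, and put
$$\rho=\rho_1+\chi(\rho_2-\rho_1),\qquad
j=j_1+\chi(j_2-j_1)-\chi'\int_{-\infty}^x(\rho_2-\rho_1).$$
Then $\partial_t\rho+\partial_xj=0$ and $\rho\geq c^2\langle x\rangle^{-2\gamma}$.
The differences $\rho-\rho_1$ and $j-j_1$ are Schwartz, the latter because $\rho_2-\rho_1$ has integral zero.
Hence $j/\rho-j_1/\rho_1$ is Schwartz. It is also odd, so
$$\varphi=\frac12\int_{-\infty}^x\Big(\frac j\rho-\frac{j_1}{\rho_1}\Big)$$
is Schwartz. Let $\omega=\sqrt{\rho/\rho_1}\,e^{i\varphi}$ and $u=\omega u_1$.
Then $\omega-1$ is Schwartz, $|\omega|$ is bounded below, and $u$ has density $\rho$ and current $j$. Define
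$$V=\frac{i\partial_tu+\partial_x^2u}u
=\frac{i\partial_t\omega+\partial_x^2\omega}\omega+2\,\frac{\partial_x\omega}\omega\,\frac{\partial_xu_1}{u_1}.$$
This function is Schwartz. It is real because $2\rho\im V=\partial_t\rho+\partial_xj=0$.
Near $t_1$ we have $u=u_1$. Near $t_2$ the functions $u$ and $u_2$ have the same density and current,
so $u/u_2$ does not depend on $x$. It tends to $1$ at infinity, and hence $u=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By scaling we may take $T=1$. We shall use the formula
\begin{equation}\label{free}
e^{it\partial_x^2}f(x)=(4\pi it)^{-1/2}e^{ix^2/4t}\int e^{-ixy/2t}e^{iy^2/4t}f(y)\,dy.
\end{equation}
Let $\chi_0\in C_0^\infty(\R)$ be even and equal to $1$ near the origin, and put $f_0=|x|^N\chi_0\in\Sigma^N$.
Since $N$ is odd, integration by parts on each half line in \eqref{free}
gives $e^{i\partial_x^2/4}f_0\in\W(4)$.

First we reverse the tail. Let $L=\lceil\sqrt N\rceil$ and, for $0\leq\nu\leq L$,
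$$\kappa^\nu(t)=\frac{p_\nu}{1+p_\nu(t-\frac12)},\qquad p_\nu=2-\frac{4\nu}L.$$
These functions solve $\kappa'=-\kappa^2$, and $\kappa^0=1/t$, $\kappa^L=-1/(1-t)$.
On $[\frac14,\frac34]$ we have $0<\kappa^{\nu-1}-\kappa^\nu\leq16/L$.
Divide $[\frac14,\frac34]$ into $L$ equal intervals,
and on the $\nu$-th one apply Lemma~\ref{lem:swap} to $\kappa^{\nu-1}$ and $\kappa^\nu$.
We obtain a real even potential $V_0$, supported in $\frac14<t<\frac34$, which satisfies \eqref{symb} and
$$\limsup_{|x|\rightarrow\infty}\ \sup_t|V_0|\leq16L+16\gamma/L\leq64\sqrt N.$$
The solution $u_0$ with this potential and with $u_0(0)=f_0$ has $u_0(\frac34)\in\W(-4)$.

Thus $u_0(\frac34)=e^{-ix^2}g$, where $g$ is an even symbol of order $-\gamma$.
By \eqref{free}, $u_0(1)$ is a constant multiple of $e^{ix^2}\widehat g(2x)$.
Away from the origin, the Fourier transform of a symbol is smooth and rapidly decreasing with all its derivatives.
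So $f_1=\chi_0u_0(1)$ has compact support and $u_0(1)-f_1\in\Sch$.

Next we prepare for Lemma~\ref{lem:glue}. For even $g_0,g_1\in C_0^\infty$,
let $u_1$ be the solution with potential $V_0$ and $u_1(0)=f_0+g_0$,
and let $u_2$ be the free solution with $u_2(1)=f_1+g_1$.
By Lemma~\ref{lem:schwartz}, both $u_1(\frac34)$ and $u_2(\frac34)$ differ from $u_0(\frac34)$ by even Schwartz functions.
We claim that $g_0,g_1$ can be chosen so that $u_1(\frac34)$ and $u_2(\frac34)$ have no zeros and have the same norm.

Call $g_0$ good if $u_1(\frac34)$ has no zeros, and let $\mathcal U$ be the propagator from time $0$ to time $\frac34$.
For any $g_0$ we have $|u_1(\frac34)|\geq c\langle x\rangle^{-\gamma}$ outside some compact interval $I$.
Since $\mathcal U$ is an isomorphism of the even Schwartz functions, in which the even test functions are dense,
there is an even $g_*\in C_0^\infty$ such that $\mathcal Ug_*$ has no zeros in $I$.
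Then $g_0+zg_*$ is good for all small $z\in\mathbb C$ which are not on the smooth curve
$$I\ni x\longmapsto-u_1(x,\tfrac34)/\mathcal Ug_*(x).$$
So the good functions approximate every $g_0$ in $L^2$.
Also, if $g_0$ is good, then $|u_1(\frac34)|\geq c\langle x\rangle^{-\gamma}$ everywhere,
and $g_0+\eps g_*$ is good for any even test function $g_*$ and all small real $\eps$.
We may take $g_*$ here with $\re\langle f_0+g_0,g_*\rangle\neq0$.
It follows that the set of norms $\|f_0+g_0\|$, with $g_0$ good, is open and is dense in a half line $(c,\infty)$.
The same holds for the norms $\|f_1+g_1\|$ for which $u_2(\frac34)$ has no zeros.
These two sets intersect. The flows are unitary, so the claim is proved.

For $t\geq\frac34$ both $u_1$ and $u_2$ are free solutions.
By the remark after Lemma~\ref{lem:swap}, they satisfy the hypotheses of Lemma~\ref{lem:glue}
on a short interval $[\frac34,\frac34+\eps]$.
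Add the potential given by that lemma to $V_0$.
The sum is real and smooth, and satisfies \eqref{symb} and \eqref{size}.
The corresponding solution goes from $f_0+g_0\neq0$ at $t=0$ to $f_1+g_1$ at $t=1$,
and it belongs to $C([0,1];\Sigma^N)$ by Lemma~\ref{lem:schwartz}.

For $n\geq2$, take the solution $\prod_ju(x_j,t)$ and the potential $\sum_jV(x_j,t)$.
\end{proof}

\section{Persistence of exponential decay}\label{sec4}

We now show that either condition in Theorem~\ref{thm2} makes the left-hand side of \eqref{formal} finite.
The usual truncation of $e^{\lambda x_1}$ by a bounded weight destroys convexity.
We use instead a weight whose $N$-th root is convex.

\begin{prop}\label{prop:moment}
Let $u$ solve \eqref{eq} and satisfy {\rm(i)}.
If $\lambda>0$ and $e^{\lambda x_1}u(0)$, $e^{\lambda x_1}u(T)\in L^2$,
then $\sup_t\|e^{\lambda x_1}u(t)\|<\infty$.
\end{prop}

\begin{proof}
After decreasing $N$ slightly, we have $x_+^Nu\in C([0,T];L^2)$.
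Choose $m>M$, $\frac12<N'<N$ and $\eps>0$ such that
\begin{equation}\label{omega}
\omega^2:=\frac{m^2}{2N'-1}+\frac\eps{N'}<\frac{\pi^2}{T^2}.
\end{equation}
Let $\Gamma$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$, with $\Gamma'=1$ on $[1,\infty)$.
For $L,R>1$ define $\phi$ by $\phi(0)=0$ and
$$\phi'=\frac1g,\qquad g(x_1)=\frac1\lambda+\frac LN\,\Gamma\Big(\frac{x_1-R}L\Big).$$
Then $\phi\leq\lambda x_1$, with equality for $x_1\leq R$, and $e^\phi=O(x_1^N)$ as $x_1\rightarrow+\infty$.
So $v=e^\phi u\in C([0,T];L^2)$. Moreover
$$0<\phi'\leq\lambda,\qquad\phi''=-g'\phi'^2\geq-\phi'^2/N.$$
For any $s>0$ we have $g'/g\leq\lambda\Gamma'(s)/N$ when $x_1-R\leq sL$, and $g'/g\leq1/(L\Gamma(s))$ otherwise.
Hence $g'/g$ tends to zero uniformly as $L\rightarrow\infty$.
So do $g''$ and $g'''$, and therefore so do $\phi''$, $\phi'''$ and $\phi''''$.

For the operators in \eqref{conj}, a computation gives
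$$\langle[S_\phi,A_\phi]v,v\rangle=4\int\phi''|Dv|^2+\int(4\phi'^2\phi''-\phi'''')|v|^2.$$
Since $\|2\phi'Dv\|\leq\|S_\phi v\|+\|\phi''v\|$, we can fix $L$, independently of $R$, so that
\begin{equation}\label{comm}
\langle[S_\phi,A_\phi]v,v\rangle\geq-\frac1{N'}\|S_\phi v\|^2-\eps\|v\|^2.
\end{equation}

Take $M<m_1<m_0<m$. By the definition of $M$ we have $\|Vv\|\leq m_1\|v\|+C_0$, with $C_0$ independent of $R$.
Let $B$ be larger than $C_0/(m_0-m_1)$, $\|e^{\lambda x_1}u(0)\|$ and $\|e^{\lambda x_1}u(T)\|$.
Consider a component $(t_1,t_2)$ of the set where $\|v(t)\|>B$.
On it we have $\|Vv\|\leq m_0\|v\|$, and at its endpoints $\|v\|=B$.
Lemma~\ref{lem:freq} and \eqref{comm} give
$$\Lambda'\geq\Big(2-\frac1{N'}\Big)\Theta^2-2m\Theta-\frac{\Lambda^2}{N'}-\eps
\geq-\frac{\Lambda^2}{N'}-N'\omega^2.$$
This says that $Y(t)=\exp\big(\frac1{N'}\int_{t_1}^t\Lambda\big)$ satisfies $Y''+\omega^2Y\geq0$.
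By \eqref{omega} and the maximum principle,
$$Y(t)\leq\frac{\max(Y(t_1),Y(t_2))}{\cos(\omega T/2)}.$$
Since $\|v(t)\|/\|v(t_1)\|$ and $Y(t)^{N'}$ agree up to a factor $e^{mT}$,
we get $\|v(t)\|\leq CB$ with $C$ independent of $R$. Now let $R\rightarrow\infty$.
\end{proof}

Under (ii), the potential cannot reverse a fast wave.
To express this we separate positive and negative frequencies, following Kenig, Ponce and Vega~\cite{KPV}.

\begin{prop}\label{prop:uc}
Let $u$ solve \eqref{eq} with $V$ bounded and satisfying {\rm(ii)}.
If $e^{x_1}u(0)$, $e^{x_1}u(T)\in L^2$, then $\sup_t\|e^{\delta x_1}u(t)\|<\infty$ for some $\delta>0$.
In particular {\rm(i)} holds.
\end{prop}

\begin{proof}
Put $M_1=\|V_1\|_\infty$ and $\eps=e^{-2M_1T}/12$.
By mollifying $V_1$ in $x_1$ and truncating $V_2$, we can write $V=W_1+W_2+W_3$, where
$$|W_1|\leq M_1,\qquad\partial_{x_1}W_1\in L^\infty,\qquad\|W_2\|_{L^1_tL^\infty_x}\leq\eps,$$
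and $W_3$ is bounded and vanishes for large $x_1$.
Let $\chi:\R\rightarrow[0,1]$ be smooth, $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.
For $0<\delta<1<R$, define $\phi$ by $\phi(0)=0$ and $\phi'=\delta\chi(x_1-R)$.
The weight $e^\phi$ is bounded, so $v=e^\phi u\in C([0,T];L^2)$.
Also $\|W_3v\|\leq C_0$, with $C_0$ independent of $\delta$ and $R$.

Take smooth real functions with $\theta_+^2+\theta_-^2=1$ and $\theta_\pm(\xi)=0$ for $\pm\xi\leq-1$.
For $K>1$ put $\Pi_\pm=\theta_\pm(D/K)$.
The convolution kernel $k$ of $\Pi_\pm$ has $\|x_1k\|_{L^1}\leq C/K$, and so
$$\|[\Pi_\pm,W_1]\|_{L^2\rightarrow L^2}\leq C\|\partial_{x_1}W_1\|_\infty/K.$$
The symbols $\pm\chi(x_1-R)\,\xi\,\theta_\pm(\xi/K)^2$ have order one and are bounded below by $-K$.
The sharp G\aa rding inequality \cite[Theorem 18.1.14]{H1} therefore gives
$$\pm\re\langle S_\phi\Pi_\pm^2v,v\rangle\geq-C_K\delta\|v\|^2,$$
uniformly in $R$. Since $\Pi_\pm$ commutes with $\Delta$ and $\phi'^2\leq\delta$, we obtain from \eqref{conj} that
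$$\pm\frac d{dt}\|\Pi_\pm v\|^2\geq-2M_1\|\Pi_\pm v\|^2-\beta(t)\|v\|^2-2C_0\|v\|,$$
where $\beta(t)=2\|W_2(t)\|_\infty+C\|\partial_{x_1}W_1\|_\infty/K+C_K\delta$.
Choose first $K$ and then $\delta$ so that $\int_0^T\beta\leq3\eps$.
Apply Gronwall's inequality backward from $T$ for the upper sign and forward from $0$ for the lower sign, and add.
With $E=\sup_t\|v(t)\|<\infty$, we find
$$E^2\leq e^{2M_1T}\big(\|v(0)\|^2+\|v(T)\|^2+6\eps E^2+4C_0TE\big).$$
By the choice of $\eps$, this bounds $E$ independently of $R$. Let $R\rightarrow\infty$.
\end{proof}

\section{Global unique continuation}\label{sec5}

Suppose that $u$ satisfies the hypotheses of Theorem~\ref{thm2} and is not zero.
By Propositions~\ref{prop:moment} and~\ref{prop:uc},
\begin{equation}\label{allexp}
\sup_t\|e^{\lambda x_1}u(t)\|<\infty\quad\text{for all }\lambda\geq0.
\end{equation}
From now on we use only \eqref{morgan}, \eqref{allexp} and the boundedness of $V$.
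The product $Tab$ is invariant under scaling, so we take $T=1/2$. Then $ab>\sin(\pi/p)$.

For $y\in Q=[0,\infty)^2\setminus\{0\}$ define
$$\lambda=y_1+y_2,\qquad t=\frac{y_2}{2(y_1+y_2)},\qquad F(y)=\log\big\|e^{\lambda x_1}u(t)\big\|.$$
Let $\varrho(y)$ be the variance of $\lambda x_1$ for the probability density proportional to $e^{2\lambda x_1}|u(x,t)|^2$.
Both $F$ and $\varrho$ are continuous, by \eqref{allexp}. We write $M_0=\|V\|_\infty+1$ and
$$y\wedge e=y_1e_2-y_2e_1,\qquad\delta_e^2F(y)=F(y+e)+F(y-e)-2F(y).$$

\begin{lem}\label{lem:F}
The function $F$ has the following properties.
\begin{enumerate}
\item[(a)] $F((1-\theta)y+\theta y')\leq(1-\theta)F(y)+\theta F(y')+C$ for $y,y'\in Q$ and $0\leq\theta\leq1$.
\item[(b)] Suppose that the segment $y+\sigma e$, $|\sigma|\leq\tau$, lies in $Q$,
and that $\varrho\leq\varrho_0\in(0,\infty]$ and $M_0|dt/d\sigma|\leq m$ on it. Then, for $0<\eps<1$,
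$$\delta^2_{\tau e}F(y)\geq\tau^2\Big(\frac{(2-\eps)(y\wedge e)^2}{4\varrho_0}-\frac{m^2}\eps\Big)-2m\tau.$$
\item[(c)] $\delta^2_{\eta y}F(y)\geq\frac12\log(1+4\eta^2\varrho(y))$ for $0<\eta<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a line $y+\sigma e$, the derivative $\lambda'$ is constant and $t'=(y\wedge e)/(2\lambda^2)$.
By \eqref{conj}, $v(\sigma)=e^{\lambda x_1}u(t)$ solves $v'=Sv+Av-it'Vv$, where
$$S=\lambda'x_1+\frac{y\wedge e}\lambda D,\qquad A=it'(\Delta+\lambda^2).$$
We mollify as in Section~\ref{sec2}. Powers of $x_1$ cause no difficulty, because of \eqref{allexp} and $\lambda>0$.
We have $S'=-2t'\lambda'D$ and $[S,A]=2t'\lambda'D$, so Lemma~\ref{lem:freq} gives
\begin{equation}\label{line}
\Big|\frac{dF}{d\sigma}-\Lambda\Big|\leq M_0|t'|,\qquad\Lambda'\geq2\Theta^2-2M_0|t'|\Theta.
\end{equation}

For (a), let $0\leq\sigma\leq1$ parametrize the segment, and let $\lambda_0,\lambda_1$ be the values of $\lambda$ at its ends.
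Then $|t'|\leq\lambda_0\lambda_1/(2\lambda^2)$. Hence $\sigma(1-\sigma)|t'|\leq1/8$ and $\int_0^1|t'|\leq1/2$.
By \eqref{line}, $\Lambda'\geq-M_0^2t'^2/2$.
Integrating against the Green function of $[0,1]$, which is at most $\sigma(1-\sigma)$,
we obtain (a) with $C$ depending only on $M_0$.

For (b), note that $[\lambda x_1,S]=i\,y\wedge e$.
Heisenberg's inequality gives $\varrho\,\Theta^2\geq(y\wedge e)^2/4$.
Insert this in $\Lambda'\geq(2-\eps)\Theta^2-m^2/\eps$ and integrate twice.

For (c), let $X,X'$ be independent copies of the random variable $\lambda x_1$.
Since $t$ is constant along rays,
$$\delta^2_{\eta y}F(y)=\tfrac12\log\big(\mathbb Ee^{2\eta X}\,\mathbb Ee^{-2\eta X}\big)
=\tfrac12\log\mathbb E\cosh\big(2\eta(X-X')\big).$$
Now use $\cosh s\geq1+s^2/2$.
\end{proof}

We pass to large scales by taking a relaxed limit, as in the theory of viscosity solutions~\cite{CIL}.
For $z\in(0,\infty)^2$ put
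$$F_R(z)=R^{-1}F(R^{1/q}z_1,R^{1/p}z_2),\qquad
G(z)=\limsup_{R\rightarrow\infty,\ z'\rightarrow z}F_R(z').$$
By Lemma~\ref{lem:F}(a), $G$ is convex.
The set $\{u(t):0\leq t\leq T\}$ is compact in $L^2$ and does not contain zero, so $F\geq-C(1+\lambda)$.
Young's inequality and \eqref{morgan} give
$$F(y_1,0)\leq\frac{y_1^q}{qa^q}+C,\qquad F(0,y_2)\leq\frac{y_2^p}{pb^p}+C.$$
Using (a) once more, we conclude that for every $0<\theta<1$
\begin{equation}\label{Gbound}
0\leq G(z)\leq\theta^{1-q}\frac{z_1^q}{qa^q}+(1-\theta)^{1-p}\frac{z_2^p}{pb^p}.
\end{equation}
In particular $G$ is continuous. It satisfies the following Monge--Amp\`ere inequality.

\begin{prop}\label{prop:MA}
If $\Psi$ is smooth and $G-\Psi$ has a local maximum at $z_0\in(0,\infty)^2$, then $\det\Psi''(z_0)\geq1$.
\end{prop}

\begin{proof}
Adding $|z-z_0|^4$ to $\Psi$, we may assume that the maximum is strict on a closed disc $B\subset(0,\infty)^2$ centered at $z_0$.
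Then, along some sequence $R\rightarrow\infty$, the function $F_R-\Psi$ attains its maximum over $B$
at points $z_R\rightarrow z_0$. Put
$$g(z)=R(F_R-\Psi)(z)-R(F_R-\Psi)(z_R),$$
so that $g\leq0$ on $B$ and $g(z_R)=0$.
Let $\mathcal H$ be the quadratic form $\Psi''(z_0)$.
Fix $e$ with $z_0\wedge e\neq0$, and let $\tau=R^{-3/4}$.
The change from $z$ to $y$ multiplies $z\wedge e$ by $R$.
Also $|z_j\partial_{z_j}t|\leq1/8$, so that in Lemma~\ref{lem:F}(b) we can take $m$ independent of $R$.

First, (b) with $\varrho_0=\infty$ gives $\delta_{\sigma e}^2g(z_R)\geq-CR\sigma^2-C|\sigma|$.
As $g\leq0$ and $g(z_R)=0$, it follows that
\begin{equation}\label{almost}
g(z)\geq-CR^{-1/2}\quad\text{for }z=z_R+\sigma e,\ |\sigma|\leq\tau.
\end{equation}

Next let $z$ be as in \eqref{almost}, and let $\eta=R^{-5/8}$.
Then $\delta^2_{\eta z}g(z)\leq CR^{-1/2}=o(R\eta^2)$. Hence (c) gives
$$\tfrac12\log(1+4\eta^2\varrho)\leq R\eta^2\big(\mathcal H(z_0)+o(1)\big).$$
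Since $R\eta^2\rightarrow0$, we get $\mathcal H(z_0)\geq0$.
For fixed $\eps>0$ and large $R$ we also get $\varrho\leq R(\mathcal H(z_0)+\eps)/2$ on the whole segment.

Finally, apply (b) with this bound on $\varrho$:
$$0\geq\delta^2_{\tau e}g(z_R)\geq
R\tau^2\bigg(\frac{(1-\eps/2)(z_0\wedge e)^2}{\mathcal H(z_0)+\eps}-\mathcal H(e)-o(1)\bigg)-C\tau.$$
We have $\tau=o(R\tau^2)$. Letting $R\rightarrow\infty$ and then $\eps\rightarrow0$, we find that
$$\mathcal H(z_0)>0,\qquad\mathcal H(z_0)\,\mathcal H(e)\geq(z_0\wedge e)^2.$$
Now choose $e\neq0$ orthogonal to $z_0$ with respect to $\mathcal H$.
Then $z_0\wedge e\neq0$ and $\mathcal H(z_0)\mathcal H(e)=(z_0\wedge e)^2\det\Psi''(z_0)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We linearize the Monge--Amp\`ere inequality by a partial Legendre transform,
a classical device in two variables (compare~\cite{J}). For $s\in\R$ and $w>0$ let
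$$h(s,w)=\inf_{z_1>0}\big(G(z_1,w)-sz_1\big)\in[-\infty,\infty).$$
This function is upper semicontinuous, convex in $w$, and concave and nonincreasing in $s$.
We claim that it is subharmonic in the upper half plane.
It suffices to show that $\Delta H(s_0,w_0)\geq0$ whenever a smooth function $H$ touches $h$ from above at $(s_0,w_0)$;
see \cite[Section 3.2]{H2}.

At such a point $H_{ww}\geq0$, by convexity in $w$. So we may assume that $H_{ss}<0$.
Since $h$ is nonincreasing in $s$, we have $H(s,w_0)\geq H(s_0,w_0)$ for $s$ slightly less than $s_0$.
Together with $H_{ss}<0$, this forces $z_*=-H_s(s_0,w_0)>0$.
For $(z_1,w)$ near $(z_*,w_0)$, the function
$$\Psi(z_1,w)=\max_{s\text{ near }s_0}\big(H(s,w)+sz_1\big)$$
is smooth, and $\det\Psi''(z_*,w_0)=-H_{ww}/H_{ss}$.
On the other hand, by convexity,
$$G(z_1,w)=\max_{s\in\R}\big(h(s,w)+sz_1\big),$$
and the maximum is attained exactly at the subgradients of $G(\cdot,w)$ at $z_1$.
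The concave function $h(s,w_0)+sz_*$ is touched from above at $s_0$ by $H(s,w_0)+sz_*$, which has a strict local maximum there.
So $s_0$ is its only maximum point.
It follows that $G=\Psi$ at $(z_*,w_0)$, and that the subgradients at nearby points are close to $s_0$.
Hence $G\leq\Psi$ near $(z_*,w_0)$.
Proposition~\ref{prop:MA} gives $-H_{ww}/H_{ss}\geq1$, that is, $\Delta H\geq0$. This proves the claim.

Put $A=a^p/p$ and $B=1/(pb^p)$, so that $B\sin^p(\pi/p)<A$.
From \eqref{Gbound} we have $h(0,w)\geq0$ and, for $s\geq0$ and $0<\theta<1$,
$$h(s,w)\leq-\theta As^p+(1-\theta)^{1-p}Bw^p.$$
Also $h(s,w)\leq Bw^p$ for all $s$, as we see by letting $z_1\rightarrow0$ and then $\theta\rightarrow0$ in \eqref{Gbound}.
The upper limit of $h$ at a boundary point $(s,0)$ with $s\geq0$ is thus at most $-As^p$.

The rest is the classical argument from the free case.
Let $0<\omega<\pi/p$, and write $s+iw=re^{i\vartheta}$.
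The Phragm\'en--Lindel\"of principle in the sector $0<\vartheta<\omega$ gives
$$h\leq r^p\,\frac{B\sin^p\omega\,\sin p\vartheta-A\sin p(\omega-\vartheta)}{\sin p\omega}.$$
As $\omega\uparrow\pi/p$, the numerator tends to $(B\sin^p(\pi/p)-A)\sin p\vartheta<0$,
and the denominator decreases to zero.
So $h=-\infty$ in an open sector.
Being subharmonic, $h$ is then identically $-\infty$, which contradicts $h(0,w)\geq0$.
Therefore $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $p=q=2$ in Theorem~\ref{thm2}.
If $u(0)$ and $u(T)$ vanish in $\{x_1>0\}$, then the norms in \eqref{morgan} are finite for all $a$ and $b$.
If \eqref{hardy} holds, take $a=\sqrt2/\beta$ and $b=\sqrt2/\alpha$,
for which $2Tab=4T/(\alpha\beta)>1$.
\end{proof}

\end{document}
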